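\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\RR{{\mathbb R}} \def\CC{{\mathbb C}} \def\ZZ{{\mathbb Z}} \def\DD{{\mathbb D}}
\def\cB{\mathcal{B}} \def\cC{\mathcal{C}} \def\cM{\mathcal{M}}
\def\cR{\mathcal{R}} \def\cU{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ren}{Ren}

\newtheorem*{teo*}{Main Theorem}
\newtheorem*{teo1*}{Main Theorem (first version)}
\newtheorem*{af}{Claim}
\newtheorem{teo}{Theorem}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{obs}{Remark}

\title{Smooth flows with robustly wandering chain-recurrent points}
\author{Claude}
\date{Autonomous unpublished manuscript}

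\begin{document}

\begin{abstract}
For $C^1$-generic systems, the chain-recurrent set equals the non-wandering set, and most orbits converge to chain-transitive quasi-attractors. We show that for flows both statements fail in every regularity $r>1$, including $r=\infty$.

On any closed manifold of dimension at least $3$ we build a $C^r$-open set of vector fields having a wandering open set which contains a chain-recurrent point, and which avoids the basin of every chain-transitive quasi-attractor. This disproves Hurley's conjecture for $C^r$ flows. The example rests on a renormalization operator near a saddle-focus which has an attracting cycle.
\end{abstract}

\maketitle

\section{Introduction}

The long-term behaviour of a vector field $X$ on a closed manifold $M$ can be described through its orbits or through its pseudo-orbits. Write $p\dashv p'$ if, for every $\eps>0$, one can go from $p$ to $p'$ by orbit segments of time at least $1$ and jumps smaller than $\eps$.
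\begin{itemize}
\item[--] Orbits define the \emph{non-wandering set} $\Omega(X)$: each neighborhood of a point of $\Omega(X)$ meets its own images at arbitrarily large times.
\item[--] Pseudo-orbits define the \emph{chain-recurrent set} $\cR(X)=\{p:\ p\dashv p\}$. It contains $\Omega(X)$ and splits into \emph{chain-recurrence classes} \cite{Co}.
\item[--] A \emph{quasi-attractor} is a non-empty intersection $A$ of attracting sets. Pseudo-orbits cannot leave it: if $p\in A$ and $p\dashv p'$, then $p'\in A$. Its \emph{basin} is the set of points whose $\omega$-limit set lies in $A$.
\end{itemize}
Pseudo-orbits give a complete theory, and one hopes that for typical systems they tell the truth about orbits. This hope has two classical forms. The first goes back to the work of Shub, Smale and Nitecki \cite{SS,Sh,NS}. In their terms, the equality $\Omega(X)=\cR(X)$ means that $X$ has a fine sequence of filtrations, or equivalently no $C^0$ $\Omega$-explosion.

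\begin{quest}\label{q.omega}
Does a $C^r$-generic vector field satisfy $\Omega(X)=\cR(X)$?
\end{quest}

The second is a conjecture of Hurley, who proved its $C^0$ version.

\begin{quest}[Hurley \cite{Hu}]\label{q.hurley}
For a $C^r$-generic vector field, is the union of the basins of the chain-transitive quasi-attractors dense in $M$?
\end{quest}

For $r=1$ both answers are positive. After \cite{Ar,MP}, this was obtained by Bonatti and Crovisier \cite{BC} from their connecting lemma for pseudo-orbits, which is stated for diffeomorphisms and is also available for flows (see \cite[section 8]{CY}). For $r>1$, connecting lemmas are known in particular settings, such as Lorenz attractors \cite{STW} and some partially hyperbolic diffeomorphisms with one-dimensional center \cite{SW}.

The classical obstructions in higher regularity restrict the perturbations: they are local in Gutierrez's example \cite{Gu}, conservative in KAM theory, and Hamiltonian in Herman's example \cite{He}. Generic systems may have no attractor \cite{BLY}, but this is compatible with Hurley's conjecture. Non-trivial wandering domains occur densely in Newhouse regions \cite{KS}, which does not affect generic systems.

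We answer both questions negatively, in every regularity above $C^1$.

\begin{teo1*}
Let $M$ be a closed manifold with $\dim(M)\geq 3$ and let $1<r\leq\infty$. There is a non-empty $C^r$-open set of vector fields $X$ such that $\Omega(X)\neq\cR(X)$, and such that the union of the basins of the chain-transitive quasi-attractors of $X$ is not dense.
\end{teo1*}

Both failures take place in a single open region of $M$.

\begin{teo*}
Let $\dim(M)\geq 3$ and $0<\alpha<1$. There are a $C^\infty$ vector field $X_0$, a $C^{1+\alpha}$-neighborhood $\cU$ of $X_0$ and an open set $U\subset M$ such that each $X\in\cU$ has a hyperbolic singularity $\sigma$ and a sink $q$ with the following properties, where $\cC_X$ is the chain-recurrence class of $\sigma$.
\begin{itemize}
\item[(I)] \emph{Wandering chain-recurrence}: $U$ is disjoint from $\Omega(X)$ and meets $\cC_X$.
\item[(II)] \emph{Unstable limit sets}: the $\omega$-limit set of every point of $U$ contains $\sigma$, while $\sigma$ lies in the closure of the basin of $q$.
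\item[(III)] \emph{Periodic orbit}: $\cC_X$ contains a hyperbolic periodic orbit.
\end{itemize}
\end{teo*}

The first version follows by taking $\alpha<r-1$. Indeed, by (II), a quasi-attractor whose basin meets $U$ contains $\sigma$, and hence $q$. No chain-transitive set contains both a sink and another point.

\begin{obs}
By (I) and (III), a chain-recurrence class with a hyperbolic periodic orbit can be robustly different from its homoclinic class, and robustly non-transitive. By (II), pseudo-orbits go from $U$ to $q$, but for no vector field in $\cU$ does an orbit go from $U$ to the basin of $q$.
\end{obs}

Here is the idea of the construction. In dimension $3$, the singularity $\sigma$ is a saddle-focus, whose passage map is the spiral $x\mapsto x^\lambda$ of Shilnikov \cite{Shi}. Each of the two unstable separatrices comes back closer and closer to $W^s(\sigma)$, and these returns are described by a renormalization operator. In the theory of Feigenbaum and Coullet--Tresser \cite{F,CT} such an operator has an unstable direction, so that a perturbation destroys the returns. Ours has an \emph{attracting} cycle. To find it we use the Fredholm determinant of the linearized operator (for period doubling, this determinant was studied in \cite{CCR}). Only its first three non-constant coefficients matter. We cancel two of them by adjusting parameters, and the third is then small because of an algebraic identity.

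The two separatrices follow the same cycle, and their relative scale remains free. We interleave their scales. This allows one open set to descend through all the scales by jumping from one separatrix to the other, while other orbits climb from $\sigma$ through all the scales.

The singularity is essential in this argument, so we do not address the following.

\begin{quest}
Does the Main Theorem have an analogue for diffeomorphisms, or for flows without singularities?
\end{quest}

\section{A mechanism for persistent returns to a saddle-focus}\label{s.mechanism}

\subsection{Preliminaries on the passage map}
For $\lambda=\nu+i\omega$ with $\nu,\omega>0$, consider on $\RR\times\CC$ the linear vector field
$$\Lambda_\lambda:\qquad \dot x=x,\qquad \dot z=-\lambda z .$$
Orbits enter the box $\mathbf B=\{|x|\leq1,\ |z|\leq 1\}$ through the cylinder $\Sigma=\{|x|<1,\ z=e^{i\theta}\}$, and leave it through the discs $\Delta^\pm=\{x=\pm1,\ |z|<1\}$. The point $(x,\theta)\in\Sigma$ with $\pm x>0$ leaves through $\Delta^\pm$ at
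\begin{equation}\label{e.passage}
z=e^{i\theta}|x|^\lambda .
\end{equation}

We begin with an idealized situation. Suppose that the point $z\in\Delta^+$ comes back to $\Sigma$ at $\theta=0$ and $x=\Phi(\re(Cz))$, where $C\in\CC$ and $\Phi$ is a real function close to $1+u$. The return map is then $\Phi\circ S$, where
$$S(x)=\re(Cx^\lambda).$$
Going $p$ times around the loop amounts to replacing $\Phi$ by
$$P(\Phi)=(\Phi\circ S)^{p-1}\circ\Phi ,$$
which we consider near $u=0$. We set
$$s=S'(1)=\re(\lambda C),\qquad f=P(\Phi)(0),\qquad D=P(\Phi)'(0).$$
Write the derivative of $P$ at $\Phi$ as a matrix in the basis $1,u,u^2,\dots$, and let $m_k$ be the determinant of its upper left $k\times k$ block.

\begin{lema}\label{l.square}
Assume that $p=2$, $\nu=1$, $\re C=-1$ and $\Phi=1+u$. Then $f=0$, $D=s$, and
$$m_1=1+s,\qquad m_2=2s^2+3s+1+\omega^2,\qquad m_3=\tfrac12\,m_2^2 .$$
\end{lema}
\begin{proof}
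We have $P(\Phi)(u)=1+S(1+u)$, and the derivative of $P$ is
$$h\longmapsto h(S(1+u))+S'(1+u)\,h(u).$$
With $s'=S''(1)$ and $s''=S'''(1)$, its upper left block is
$$\begin{pmatrix}1+s&-1&1\\ s'&2s&-2s\\ s''/2&3s'/2&s+s^2-s'\end{pmatrix}.$$
Thus $m_2=2s(1+s)+s'$. The sum of the last two columns is $(0,0,m_2/2)$, which gives $m_3$. Finally $\lambda(\lambda-1)=\lambda-|\lambda|^2$ when $\nu=1$, so that $s'=s+1+\omega^2$.
\end{proof}

\subsection{Three loops}\label{ss.loops}
We use three operators $P_j$, $j\in\ZZ/3\ZZ$, with constants $C_j$ and with $p_0=p_2=2$, $p_1=3$. The corresponding quantities are denoted by $s_j,f_j,D_j,m_{k,j}$, and we put
$$\ell_j=\log\left|\frac{C_{j+1}}{C_jD_j}\right| .$$
In this subsection $\nu=1$ and $\Phi=1+u$, so these are functions of $(C_0,C_1,C_2,\omega)$. Let $\omega_\infty=1/\sqrt8$ and $\lambda_\infty=1+i\omega_\infty$.

\begin{lema}\label{l.base}
There are $C_0^\infty,C_1^\infty,C_2^\infty$ such that, for $\omega=\omega_\infty$:
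\begin{itemize}
\item[(a)] $f_j=0$ and $D_j\neq0$ for each $j$. Moreover $|C_0|^2=\frac32$, $D_0=-\frac34$, $m_{3,0}=0$, and $a:=1+\re C_1>e^{100}$.
\item[(b)] The values $\ell_j^\infty$ of $\ell_j$ satisfy $\ell_0^\infty>300$ and $0<\ell_1^\infty,\ell_2^\infty<2$.
\item[(c)] The point $\xi^\infty=(C_0^\infty,C_1^\infty,C_2^\infty,\omega_\infty,1)$ is a non-degenerate zero of the map $E$ from $\RR^8$ to $\RR^8$ defined near it by
$$E(C_0,C_1,C_2,\omega,\kappa)=\Big((f_j)_j,\ (\ell_j-\kappa\,\ell^\infty_j)_j,\ \prod_j m_{1,j},\ \prod_j m_{2,j}\Big).$$
\end{itemize}
\end{lema}
\begin{proof}
We use $(\re C_j,s_j)$ as coordinates for $C_j$. Take $\re C_0=\re C_2=-1$, $s_0=-\frac34$ and $s_2=-1$. Then $C_2=-1$ and $|C_0|^2=1+(1+s_0)^2/\omega^2=\frac32$, so $\ell_2=\frac12\log\frac32$. Lemma~\ref{l.square} gives
$$m_{1,0}\neq0,\qquad m_{2,0}=m_{3,0}=0,\qquad m_{1,2}=0,\qquad m_{2,2}\neq0 .$$

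For $j=1$, write $a=1+\re C_1=e^y$, $s=s_1$ and $h(y)=\cos\omega y-\omega^{-1}\sin\omega y$. Then
$$S(x)=(a-1)\,x\,h(\log x)+s\,\omega^{-1}x\sin(\omega\log x).$$
Moreover $f_1=1+S(a)$ and $D_1=sS'(a)$. The equation $f_1=0$ reads
$$h(y)+\frac{s\sin\omega y}{\omega(a-1)}+\frac1{a(a-1)}=0 .$$
Let $y_*$ be a large zero of $h$. We have $|h'(y_*)|=|\lambda_\infty|=3/\sqrt8$. Hence for $|s|\leq1$ the equation has a simple solution $y(s)=y_*+O(1/a)$, with $y'(s)=O(1/a)$. Along it, as $y_*\to\infty$,
$$|C_1|\sim3a,\qquad |S'(a)|\sim 3a/\sqrt8,\qquad S''(a)=O(1),\qquad S''(1)\sim-|\lambda_\infty|^2a .$$
The derivatives of $\log|C_1|$ and $\log|S'(a)|$ with respect to $s$ remain bounded. Choose $s_1=e^{-2y_*}/9$. Then $\ell_1\to\frac12\log8$ and $\ell_0\to\infty$, so (a) and (b) hold for $y_*$ large.

To compute $m_{1,1}$ and $m_{2,1}$, take $\Phi=t+cu$. With $x_2=t+cS(t)$ we get $f=t+cS(x_2)$ and $D=c^3S'(t)S'(x_2)$. At $t=c=1$,
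\begin{align*}
\partial_tf&=1+(1+s)S'(a), & \partial_cf&=-1+(a-1)S'(a),\\
\partial_tD&=S''(1)S'(a)+s(1+s)S''(a), & \partial_cD&=3sS'(a)+s(a-1)S''(a).
\end{align*}
So $|m_{1,1}|$ has order $a$ and $|m_{2,1}|$ has order $a^4$. Both are non-zero.

It remains to show that a vector in the kernel of $DE(\xi^\infty)$ vanishes. The components $f_j$ give $d\re C_0=d\re C_2=0$. The two products then give $ds_2=0$ and
$$(4s_0+3)\,ds_0+2\omega\, d\omega=0,$$
that is, $d\omega=0$. Consequently $dy=y'(s_1)ds_1$. Put $n=|ds_0|+|ds_1/s_1|$. We find
$$d\ell_2=\tfrac43\,ds_0,\qquad d\ell_1=-(1+o(1))\,ds_1/s_1,\qquad d\ell_0=O(n).$$
The equations $d\ell_j=\ell_j^\infty d\kappa$ imply $n=O(|d\kappa|)$ and $|d\kappa|=O(n/\ell_0^\infty)$. For $y_*$ large this forces $n=d\kappa=0$.
\end{proof}

These parameters are now fixed. In the rest of the paper $N$ is a large integer, and $K$ denotes positive constants which do not depend on $N$.

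\subsection{An attracting cycle}
Let $R=10a$ and $R'=4R\max_j|C_j^\infty|$. Let $H$ and $H'$ be the Hardy spaces $H^2$, with real Taylor coefficients, of the discs $\{|u|<R'\}$ and $\{|u|<\delta_0\}$. We extend $S$ holomorphically by $S(x)=\frac12(Cx^\lambda+\overline Cx^{\overline\lambda})$. If $\delta_0$ is small, then $(\Phi,C_j,\lambda)\mapsto P_j(\Phi)\in H'$ is a $C^1$ map, bounded together with its derivative, on a neighborhood of $(1+u,C_j^\infty,\lambda_\infty)$ in $H\times\CC^2$. Given $\tau_j>0$ small and $D_j\neq0$, we define the rescaling
$$Z_j\colon H'\to H,\qquad Z_j\psi(u)=\tau_j^{-1}\psi(\tau_ju/D_j).$$

\begin{prop}\label{p.cycle}
For $N$ large there are $\lambda,C_j,\Phi_j$ and $\tau_j$ such that, with $D_j=P_j(\Phi_j)'(0)$:
\begin{itemize}
\item[(i)] $C_{j+1}=C_jD_j\tau_j^{\lambda-1}$;
\item[(ii)] $\Phi_{j+1}=Z_jP_j(\Phi_j)$ and $\Phi_j(0)=\Phi_j'(0)=1$;
\item[(iii)] the derivative of $Z_2P_2Z_1P_1Z_0P_0$ at $\Phi_0$ has spectral radius at most $\frac12$.
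\end{itemize}
As $N\to\infty$ one has $\lambda\to\lambda_\infty$, $C_j\to C_j^\infty$, $\Phi_j\to1+u$ in $H$, and
$$\tfrac1N\log\tau_j\to-\ell_j^\infty,\qquad \tau_j^{\nu-1}\to e^{\ell_j^\infty}.$$
\end{prop}
\begin{proof}
The unknowns are a point $\xi=(C_0,C_1,C_2,\omega,\kappa)$ in a small closed ball centered at $\xi^\infty$, and $e=(e_0,e_1,e_2)\in H^3$ with $e_j(0)=e_j'(0)=0$ and $\|e_j\|\leq1/N$. Put
$$\Phi_j=1+u+e_j,\qquad \lambda=1-\frac{\kappa\,\omega}{N\omega_\infty}+i\omega .$$
For these data we compute $f_j,D_j,\ell_j,m_{k,j}$ and the derivative $L_j\colon H\to H'$ of $P_j$ at $\Phi_j$. As $N\to\infty$ they converge uniformly to their values in section~\ref{ss.loops}. Using a continuous branch of the argument, define $\tau_j$ by
$$\omega\log\tau_j=\arg\frac{C_{j+1}}{C_jD_j}-2\pi\left\lfloor\frac{N\omega_\infty\ell_j^\infty}{2\pi}\right\rfloor .$$
Then $\tau_j$ is exponentially small in $N$, and $(\nu-1)\log\tau_j\to\kappa\,\ell_j^\infty$ uniformly. Condition (i) reduces to $\ell_j=(\nu-1)\log\tau_j$.

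Let $\cM=Z_2L_2Z_1L_1Z_0L_0$, $\tau=\tau_0\tau_1\tau_2$ and $D=D_0D_1D_2$.

\begin{af}
Uniformly in $(\xi,e)$, one has for $k=1,2,3$
$$\tr\wedge^k\cM=\tau^{k(k-3)/2}D^{-k(k-1)/2}\Big(\prod_jm_{k,j}+o(1)\Big),$$
and $|\tr\wedge^k\cM|\leq(K\tau^{1/8})^{k^2}$ for $k\geq4$.
\end{af}
\begin{proof}
In the orthonormal bases $(u/\delta_0)^n$ and $(u/R')^n$, the operator $Z_j$ is diagonal with entries $\tau_j^{-1}\varrho^n$, where $\varrho=\tau_jR'/(D_j\delta_0)\to0$. So $\wedge^kZ_j$ is diagonal too. Its largest entry is $\tau_j^{-k}\varrho^{k(k-1)/2}$, on the product of the first $k$ basis vectors. The sum of the moduli of all its entries is the modulus of this one multiplied by
$$\prod_{n=1}^k(1-|\varrho|^n)^{-1}=1+O(|\varrho|).$$
Thus $\wedge^kZ_j$ is its largest entry times an operator which is $O(|\varrho|)$-close, in trace norm, to a rank one coordinate projection. The corresponding entry of $\wedge^kL_j$ is $m_{k,j}(\delta_0/R')^{k(k-1)/2}$, and $\|\wedge^kL_j\|\leq K^k$. This gives the first estimate. It also gives $|\tr\wedge^k\cM|\leq K^{k^2}\tau^{k(k-3)/2}$, and $k(k-3)/2\geq k^2/8$ for $k\geq4$.
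\end{proof}

By the claim, the continuous map
$$E_N(\xi,e)=\Big((f_j-\tau_j)_j,\ \big(\ell_j-(\nu-1)\log\tau_j\big)_j,\ \tau\tr\cM,\ \tau D\tr\wedge^2\cM\Big)$$
converges uniformly to $E(\xi)$. Define also
$$\widehat e_{j+1}(u)=\tau_j^{-1}\big(P_j(\Phi_j)(\tau_ju/D_j)-f_j\big)-u .$$
This function vanishes to second order at $0$, and is bounded by $K\tau_j$ on $\{|u|<2R'\}$. Therefore, if the ball is small and $N$ is then large, the map
$$(\xi,e)\longmapsto\big(\xi-DE(\xi^\infty)^{-1}E_N(\xi,e),\ \widehat e\,\big)$$
sends the closed convex set of unknowns into a compact subset of itself. Schauder's theorem gives a fixed point. It satisfies (i), (ii) and $\tr\cM=\tr\wedge^2\cM=0$. The ball can be taken arbitrarily small, so we may choose these fixed points with $\xi\to\xi^\infty$.

Since $m_{3,0}=0$ at $\xi^\infty$, the claim now gives $\tr\wedge^3\cM\to0$. Hence
$$\det(I-z\cM)=\sum_{k\geq0}(-z)^k\tr\wedge^k\cM$$
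tends to $1$ uniformly on $\{|z|\leq2\}$. For a trace class operator, the zeros of this determinant are the inverses of the non-zero eigenvalues \cite[chapter 3]{Si}. This proves (iii).
\end{proof}

From now on we write $\lambda_N$ for the value of $\lambda$ given by proposition~\ref{p.cycle}. Its real part is less than $1$. When $\lambda$ varies near $\lambda_N$, we keep the $C_j$ fixed, and we let the real numbers $\tau_j,D_j$ vary continuously so that (i) remains true. We always write $\tau=\tau_0\tau_1\tau_2$.

\subsection{Stability among general transitions}
The transition maps of an actual flow depend on two variables and are not analytic. We fix $0<\beta<1$ and let $\DD=\{w\in\CC:\ |w|\leq R\}$.

\begin{defi}
A \emph{transition} is a $C^{1+\beta}$ map $\Gamma=(g,\vartheta)\colon\DD\to\RR^2$. Its \emph{return map} is $T(w)=e^{i\vartheta(w)}g(w)^\lambda$, defined where $g>0$. Its \emph{renormalization of type $j$} is
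$$\Ren_j\Gamma(w)=(\tau_j^{-1}g,\vartheta)\big(T^{p_j-1}(\tau_j^\lambda w)\big).$$
\end{defi}

Let $\overline\Gamma_j(w)=(\Phi_j(\re(C_jw)),0)$. For $\lambda=\lambda_N$ one has $\Ren_j\overline\Gamma_j=\overline\Gamma_{j+1}$. There are $\delta_1>0$ and a neighborhood size, both independent of $N$, such that for $(\Gamma,\lambda)$ that close to $(\overline\Gamma_j,\lambda_N)$ the following holds on $\{|w|\leq\delta_1\}$:
\begin{itemize}
\item[(B)] The maps $\Gamma\circ T^i$, $0\leq i<p_j$, are defined and bounded by $K$ in $C^{1+\beta}$. Moreover $\frac12<|T|<2$, and for $j=1$ also $\frac12<|T^2|<2a$.
\end{itemize}

\begin{prop}\label{p.stable}
If $N$ is large, then for each $\eta>0$ there is $\delta>0$ with the following property. If $|\lambda-\lambda_N|<\delta$ and $\|\Gamma_0-\overline\Gamma_0\|_{C^{1+\beta}}<\delta$, then the transitions $\Gamma_{n+1}=\Ren_n\Gamma_n$ are defined for all $n\geq0$, and $\|\Gamma_n-\overline\Gamma_n\|_{C^{1+\beta}}<\eta$.
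\end{prop}
Here the indices of $\Ren$ and $\overline\Gamma$ are taken modulo $3$.
\begin{proof}
A \emph{model of type $j$} is a transition of the form
$$w\longmapsto\big(\Phi(\re(C_je^{i\varphi}w)),\ \vartheta\big),$$
where $\Phi\in H$ and $\varphi,\vartheta$ are real constants. By (i), its renormalization is the model of type $j+1$ with the same $\varphi,\vartheta$ and with the function $\widehat\Phi=Z_jP_j(\Phi)$, where $P_j$ is computed with $C_je^{i(\varphi+\vartheta)}$ in place of $C_j$.

By (iii) and continuity in the parameters, there are arbitrarily small neighborhoods $\cB_j$ of $\Phi_j$, and $\eps>0$, with this property: if $\Phi\in\cB_j$ and $|\lambda-\lambda_N|,|\varphi|,|\vartheta|\leq\eps$, then the $\eps$-ball around $\widehat\Phi$ lies in $\cB_{j+1}$. We take $\cB_j$ within distance $1/N$ of $\Phi_j$.

\begin{af}
For $N$ large there is $K_N$ such that the following holds for small $d$. If $\Gamma$ is $d$-close in $C^{1+\beta}$ to such a model, then $\Ren_j\Gamma$ is $d/2$-close to a model $(\Phi',\varphi',\vartheta')$ with
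$$\|\Phi'-\widehat\Phi\|+|\varphi'-\varphi|+|\vartheta'-\vartheta|\leq K_Nd .$$
\end{af}
\begin{proof}
The models are bounded in $C^3$ independently of $N$. Hence the maps $\Gamma\circ T^{p_j-1}$ computed for $\Gamma$ and for the model differ by at most $Kd$ in $C^{1+\beta}$ on $\{|w|\leq\delta_1\}$. Expand this difference at $0$ and substitute $\tau_j^\lambda w$. We find that $\Ren_j\Gamma$ is the sum of the renormalized model, of the map
$$w\mapsto\big(c_0+\re(c_1w),\ c_2\big),$$
and of a remainder of $C^{1+\beta}$ norm at most
$$K\big(\tau_j^{\nu(1+\beta)-1}+\tau_j^\nu\big)\,d .$$
Here $|c_0|\leq Kd/\tau_j$, $|c_2|\leq Kd$ and $|c_1|\leq K\tau_j^{\nu-1}d\leq Kd$. Since $\nu\to1$, the remainder is at most $d/4$ for $N$ large.

Write $\widehat\Phi=b_0+b_1u+e(u)$ with $e(0)=e'(0)=0$. As $N\to\infty$ we have $b_1\to1$ and $\|e\|\to0$. Define real numbers $b_1',\varphi'$ close to $b_1,\varphi$ by
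$$b_1'C_{j+1}e^{i\varphi'}=b_1C_{j+1}e^{i\varphi}+c_1,$$
and put $\Phi'=b_0+c_0+b_1'u+e(u)$ and $\vartheta'=\vartheta+c_2$. This model absorbs the affine terms. The error made is
$$e\big(\re(C_{j+1}e^{i\varphi'}w)\big)-e\big(\re(C_{j+1}e^{i\varphi}w)\big),$$
whose norm is at most $K\|e\|\,|\varphi'-\varphi|\leq K\|e\|d\leq d/4$.
\end{proof}

Take $\delta$ small, with $\delta<\eps$ and $2K_N\delta<\eps$. By induction, $\Gamma_n$ is $2^{-n}\delta$-close to a model with $\Phi\in\cB_n$ and $|\varphi|,|\vartheta|\leq2K_N\delta(1-2^{-n})$. Since the $\cB_j$ and $\eps$ can be arbitrarily small, the proposition follows.
\end{proof}

\section{Construction of the example}\label{s.example}
We work in dimension $3$ until section~\ref{ss.higher}. We say that a flow is \emph{close} to a given smooth flow if its time-$t$ maps, $|t|\leq2$, are $C^1$-close to the given ones and are bounded in $C^{1+\alpha}$ by a fixed constant. This holds for vector fields in a small $C^{1+\alpha}$-neighborhood.

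\subsection{Linearizing coordinates}
The next lemma is a form of Hartman's theorem \cite{Har}; see \cite{N} for the H\"older case with parameters. We include the argument because we need an exponent which does not depend on $N$. Let $\mathbf B'$ be a fixed box, much larger than $\mathbf B$.

\begin{lema}\label{l.linear}
There is $\beta>0$ such that the following holds for all large $N$. If a flow on $\mathbf B'$ is close enough to that of $\Lambda_{\lambda_N}$, then there is a chart near $\mathbf B$, arbitrarily $C^{1+2\beta}$-close to the identity, in which it is the flow of a constant multiple of $\Lambda_\lambda$, with $\lambda$ arbitrarily close to $\lambda_N$.
\end{lema}
\begin{proof}
We use the following interpolation fact. If the $n$-th term of a series is $O(\eps\chi^n)$ in $C^1$, with $\chi<1$, and $O(\eps K^n)$ in $C^{1+\alpha'}$, then the sum is $O(\eps)$ in $C^{1+\alpha''}$, for some $\alpha''>0$ which depends only on $\chi,K,\alpha'$. Below, $\eps$ is small and the exponent $\alpha'$ decreases finitely many times, independently of $N$.

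After an affine change of coordinates and a rescaling of time, the flow fixes $0$ and has linear part $\Lambda_\lambda$. Its time-one map is $F=F_0+(G,Q)$, where $F_0(x,z)=(Ax,Bz)$ with $A=\exp(1)$ and $B=\exp(-\lambda)$, and $(G,Q)$ is $\eps$-small in $C^{1+\alpha'}$. Straighten the local stable and unstable manifolds. On the stable one we have $\|DQ(z)\|\leq\eps|z|^{\alpha'}$. As $B$ is conformal, the interpolation fact applies to
$$\lim B^{-n}F^n=\mathrm{id}+\sum_{n\geq0}B^{-n-1}Q\circ F^n,$$
and this map linearizes $F$ there. We treat the unstable manifold in the same way, using $F^{-1}$. We may thus assume that $(G,Q)$ vanishes on $\{x=0\}$ and on $\{z=0\}$. After a cut-off far from $\mathbf B$, it has compact support in $\RR^3$.

Now $\|\partial_x(G,Q)\|\leq\eps|z|^{\alpha'}$ and $|Q|\leq\eps|z|$. For $(x,z)$ in a bounded set, the iterates $(x_n,z_n)=F^n(x,z)$ satisfy $|z_n|\leq K(|B|+\eps)^n$, $\|DF^n\|\leq(A+\eps)^n$ and
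$$\|Dz_{n+1}\|\leq(|B|+\eps)\|Dz_n\|+\eps|z_n|^{\alpha'}(A+\eps)^n .$$
Hence $\|Dz_n\|\leq K(\chi A)^n$ and $\|D(G\circ F^n)\|\leq K\eps(\chi A)^n$ for some $\chi<1$. The interpolation fact applies to
$$\widetilde x=\lim A^{-n}x_n=x+\sum_{n\geq0}A^{-n-1}G\circ F^n ,$$
and $\widetilde x\circ F=A\widetilde x$. The symmetric argument for $F^{-1}$ gives $\widetilde z=\lim B^nz_{-n}$, with $\widetilde z\circ F=B\widetilde z$. So $\Psi=(\widetilde x,\widetilde z)$ linearizes $F$. If $\phi_t$ denotes the flow, Sternberg's average $\int_0^1\exp(-t\Lambda_\lambda)\circ\Psi\circ\phi_t\,dt$ linearizes $\phi_t$ near $\mathbf B$.
\end{proof}

We apply proposition~\ref{p.stable} with this $\beta$. We then fix $N$, large enough for that proposition and for the finitely many asymptotic estimates below.

\subsection{Choice of the relative scale}
In this subsection $\lambda=\lambda_N$. Put $\mu=\tau^{1/2}$ and $\overline g(w)=\Phi_0(\re(C_0w))$.

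\begin{lema}\label{l.critical}
There are $w_*,w'$ with $3<|w_*|<R/2$, $2<|w'|<3$, $\overline g(w_*)=-\mu$ and $\overline g(w')<0$, which have the following property. Let $\rho=w'\mu^{-\lambda}$ and
$$F_1(w)=\rho\,|\overline g(w)|^\lambda,\qquad F_2(w)=\rho^{-1}\tau^{-\lambda}|\overline g(w)|^\lambda .$$
Then $F_1(w_*)=w'$, $F_2(w')=w_*$ and $D(F_2\circ F_1)(w_*)=0$.
\end{lema}
\begin{proof}
For $y$ in a bounded real interval, define $w'(y)$ by
$$C_0w'(y)=(1+i\nu/\omega)\,\Phi_0^{-1}(-\mu e^y).$$
Then $\overline g(w'(y))=-\mu e^y$ and $\re(\lambda C_0w'(y))=0$. As $N\to\infty$, the point $w'(y)$ tends uniformly to $w_\infty=-(1+i/\omega_\infty)/C_0^\infty$, whose modulus is $\sqrt6$.

Let $J$ be the interval of length $2\pi/\omega_\infty$ on which $|e^{\lambda_\infty y}/w_\infty|$ increases from $4$. The function $1+\re(C_0^\infty e^{\lambda_\infty y}/w_\infty)$ takes both signs on $J$. So for $N$ large there is $y\in J$ such that $w_*=e^{\lambda y}/w'(y)$ satisfies $\overline g(w_*)=-\mu$. Take $w'=w'(y)$. Then $F_1(w_*)=w'$, and
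$$F_2(w')=\frac{\mu^\lambda}{w'}\,\tau^{-\lambda}\mu^\lambda e^{\lambda y}=w_* .$$
The image of $DF_1(w_*)$ lies in $\RR\,\lambda w'$. This line is in the kernel of $D\overline g(w')$, because $\re(\lambda C_0w')=0$.
\end{proof}

Fix $0<\eps_0<1$ so that $F_2\circ F_1$ maps the closed disc of center $w_*$ and radius $\eps_0$ into the disc of radius $\eps_0/4$. We also require that $F_1$ maps this disc into the interior of $\DD$, and that $\overline g<0$ on the disc and on its image.

\subsection{Construction of a vector field}
Let $t^-=R^{-2}$. Choose $t^+>0$ and angles $\theta^\pm$ such that the numbers $\zeta^\pm=e^{i\theta^\pm}(t^\pm)^\lambda$ satisfy $\zeta^-/\zeta^+=\rho$. Then
\begin{equation}\label{e.ratio}
K^{-1}\mu\leq t^+/t^-\leq K\mu .
\end{equation}
Put $r_*=\tau_0^{1/4}t^-$, which is much larger than $\mu t^-$. In $\Delta^+$, consider the spiral $x\mapsto e^{i\theta^-}x^\lambda$ and its points $z_1,z_2$ with $x=r_*$ and $x=r_*/2$. Choose small discs $B_1,B_2$ centered at these points, disjoint from each other and from $\zeta^+\DD$. Choose also a diameter of $B_2$ transverse to the spiral.

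We now take $\eta>0$ small with respect to all these choices, and let $\delta$ be given by proposition~\ref{p.stable}. There is a $C^\infty$ vector field $X_0$ on a $3$-ball with the following properties.
\begin{itemize}
\item[(P1)] On $\mathbf B'$ it coincides with $\Lambda_{\lambda_N}$. We call $\sigma$ the singularity at the origin.
\item[(P2)] For $w\in\DD$, the orbit of $\zeta^\pm w\in\Delta^\pm$ first comes back to $\mathbf B$ at the point
$$(x,\theta)=\big(\pm t^\pm g_0^\pm(w),\ \theta^\pm+\vartheta_0^\pm(w)\big)\in\Sigma,$$
where $\Gamma_0^\pm=(g_0^\pm,\vartheta_0^\pm)$ is $\delta/2$-close to $\overline\Gamma_0$ in $C^{1+\beta}$.
\item[(P3)] The disc $B_1$ lies in the basin of a hyperbolic sink $q$.
\item[(P4)] There is a hyperbolic periodic orbit $\gamma$ of saddle type. Its stable manifold crosses $B_2$ along the chosen diameter, and its unstable manifold meets $W^s(\sigma)$ transversally.
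\end{itemize}
To build it, take $g_0^\pm=\overline g$ and $\vartheta_0^\pm(w)=c^\pm+d^\pm\im(C_0w)$. The small real constants $c^\pm,d^\pm$ can be chosen so that the two maps in (P2) are embeddings, have disjoint images and respect the co-orientations given by the flow. Place the local models of $\sigma$, $q$ and $\gamma$ in disjoint regions. Each connection in (P2)--(P4) prescribes a map between two discs transverse to the flow, and is realized by a flow box. These five boxes can be taken disjoint. Finally, extend the vector field arbitrarily to the ball, and then to any closed $3$-manifold.

\subsection{First robust properties}
Consider any flow close enough to that of $X_0$, and use the coordinates of lemma~\ref{l.linear}. Then \eqref{e.passage} holds, with $\lambda$ close to $\lambda_N$. We keep $t^\pm$ and $\theta^\pm$, and recompute $\zeta^\pm$ and $\rho=\zeta^-/\zeta^+$ with the new $\lambda$.

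The new transition maps are $C^1$-close to the old ones and bounded in $C^{1+2\beta}$. Hence (P2) persists, with $\delta$ in place of $\delta/2$. Properties (P3) and (P4) persist too, the diameter being replaced by a nearby curve. Proposition~\ref{p.stable} therefore gives transitions $\Gamma_n^\pm=(g_n^\pm,\vartheta_n^\pm)$ which are $\eta$-close to $\overline\Gamma_n$ for all $n$. Put
$$t_n^\pm=t^\pm\tau_0\cdots\tau_{n-1},\qquad \zeta_n^\pm=e^{i\theta^\pm}(t_n^\pm)^\lambda ,$$
where the indices of the $\tau_j$ are taken modulo $3$.

\begin{lema}\label{l.levels}
For $n\geq0$ and $w\in\DD$, the orbit of $\zeta_n^\pm w\in\Delta^\pm$ reaches $\Sigma$ at
$$\big(\pm t_n^\pm g_n^\pm(w),\ \theta^\pm+\vartheta_n^\pm(w)\big).$$
In between, it meets $\Delta^+\cup\Delta^-$ only at points $\zeta_m^\pm v\in\Delta^\pm$ with $m<n$ and $\frac12<|v|<2a$. If $m$ is a multiple of $3$, then $|v|<2$.
\end{lema}
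\begin{proof}
The case $n=0$ is (P2). Assume the statement for $n$. By \eqref{e.passage}, if $g_n^\pm(w)>0$ then the orbit next leaves $\mathbf B$ at $\zeta_n^\pm T(w)\in\Delta^\pm$, where $T$ is the return map of $\Gamma_n^\pm$. Apply this $p_n-1$ times to $\zeta_{n+1}^\pm w=\zeta_n^\pm\tau_n^\lambda w$, and then follow the transition $\Gamma^\pm_n$ once more. The definition of $\Ren_n$ gives the arrival point, and (B) gives the bounds on $v$.
\end{proof}

\subsection{Orbits which descend}
Let $V_k=\{\zeta_{3k}^-w:\ |w-w_*|<\eps_0\}\subset\Delta^-$, and let $V_k'$ be the concentric closed disc of half the radius.

\begin{prop}\label{p.descent}
The forward orbit of each point of $V_1$ accumulates on $\sigma$ and never returns to $V_1$.
\end{prop}
\begin{proof}
Start from $\zeta_{3k}^-w\in V_k$. Since $g_{3k}^-(w)<0$, lemma~\ref{l.levels} brings the orbit to $\Sigma$ with $x>0$. It then leaves through $\Delta^+$ at $\zeta_{3k}^+w_1$, where
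$$w_1=\rho\,e^{i\vartheta_{3k}^-(w)}\,|g_{3k}^-(w)|^\lambda .$$
This point is close to $F_1(w)$, so $g_{3k}^+(w_1)<0$. The orbit thus comes back to $\Sigma$ with $x<0$, and leaves through $\Delta^-$ at $\zeta_{3k+3}^-w_2$, where
$$w_2=\rho^{-1}\tau^{-\lambda}e^{i\vartheta_{3k}^+(w_1)}\,|g_{3k}^+(w_1)|^\lambda .$$
These expressions are close to $F_1$ and $F_2$ uniformly in $k$. For $\eta$ small, the orbit therefore arrives in $V'_{k+1}$.

So an orbit from $V_1$ visits all the $V_k$. Since $\zeta_{3k}^-\to0$, it passes arbitrarily close to $\sigma$. Its later intersections with $\Delta^-$ lie in the $V_k$ with $k\geq2$, or are points $\zeta_m^-v$ as in lemma~\ref{l.levels}. Divided by $|\zeta_3^-|$, their moduli are less than $2$ (for $k\geq2$, or $m\geq3$) or greater than $R$ (for $m<3$). For points of $V_1$ this quotient lies between $2$ and $R$.
\end{proof}

\subsection{Orbits which climb}
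An \emph{$r$-arc} is a continuous arc in $\Sigma$ on which $x$ takes both values $r$ and $-r$, and on which a lift of $\theta$ varies by at most $2$. An $r$-arc is also an $r'$-arc for $0<r'<r$. Set
$$I_k^\pm=\big[\tau_0\,t_{3k}^\pm,\ \tau_0^{1/4}t_{3k}^\pm\big].$$

\begin{lema}\label{l.double}
If $r\in I_k^\pm$, then every $r$-arc has a sub-arc whose orbits come back to $\Sigma$ along a $2r$-arc on which $|\theta-\theta^\pm|<\eta$.
\end{lema}
\begin{proof}
Write $t=t_{3k}^\pm$ and $\bar r=r/t$. Let $T$ be the return map of $\Gamma_{3k}^\pm$, and let $\psi=g_{3k}^\pm\circ T$ on $\{|w|\leq\delta_1\}$. The orbit of $\zeta_{3k}^\pm w$ reaches $\Sigma$ at a point with $x=\pm t\psi(w)$ and $|\theta-\theta^\pm|<\eta$. Since $p_0=2$, we have $\psi(\tau_0^\lambda w)=\tau_0g_{3k+1}^\pm(w)$. Together with (B), this gives
$$|\psi(w)-\re(\widehat Cw)|\leq2\tau_0+K|w|^{1+\beta},$$
where $\widehat C$ is close to $C_1\tau_0^{1-\lambda}=C_0D_0$. By lemma~\ref{l.base}(a), $|\widehat C|>0.9$.

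Take a sub-arc on which $\pm x$ runs from $e^{-30}r$ to $r$ and stays between these values. Its orbits leave through $\Delta^\pm$ at $\zeta_{3k}^\pm w$, with $w=e^{i(\theta-\theta^\pm)}(|x|/t)^\lambda$. Since $30\,\omega>2\pi+2$, the argument of $w$ makes a full turn. Moreover $|w|\leq\tau_0^{\nu/4}$ is small, and
$$|w|\geq e^{-30}\,\bar r^{\,\nu}\geq e^{-30}\,\tau_0^{(\nu-1)/4}\,\bar r\geq e^{40}\,\bar r ,$$
because $\tau_0^{\nu-1}$ is close to $e^{\ell_0^\infty}$ and $\ell_0^\infty>300$. At points where $\widehat Cw$ is real, $\psi(w)$ has the sign of $\widehat Cw$, and
$$|\psi(w)|\geq\tfrac12|w|-2\tau_0\geq2\bar r .$$
Both signs occur.
\end{proof}

\begin{cor}\label{c.climb}
For every $r>0$, every $r$-arc has a sub-arc whose orbits come back to $\Sigma$ along an $r_*$-arc on which $|\theta-\theta^-|<\eta$.
\end{cor}
\begin{proof}
Use the coordinate $y=\log(r/t^-)/\log\tau$. By lemma~\ref{l.base}(b), the number $y_0=\log\tau_0/\log\tau$ lies in $(0.98,1)$. The interval $I_k^-$ becomes $k+[y_0/4,y_0]$. By \eqref{e.ratio}, the interval $I_k^+$ contains $k+[0.76,1.47]$. Hence these intervals cover $(0,r_0]$, where $r_0=\max I_0^-$ is close to $r_*$. Finitely many applications of lemma~\ref{l.double} give an $r_0$-arc. One more application, with $I_0^-$, concludes.
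\end{proof}

\subsection{Properties (I), (II) and (III) of the theorem}
Apply corollary~\ref{c.climb} to the segments $\{\theta=0,\ |x|\leq r\}$ with $r\to0$. We obtain $r_*$-arcs with $|\theta-\theta^-|<\eta$, all of whose points come from points arbitrarily close to $\sigma$. We follow three parts of such an arc.
\begin{itemize}
\item[--] A point with $x=r_*$ leaves $\mathbf B$ through $B_1$. Thus $\sigma$ lies in the closure of the basin of $q$.
\item[--] A short sub-arc crossing $x=r_*/2$ leaves along a curve which is $C^0$-close to the spiral near $z_2$, and so meets $W^s(\gamma)$. Thus pseudo-orbits go from $\sigma$ to $\gamma$. By (P4) they also go back, so $\gamma\subset\cC_X$. This is (III).
\item[--] A point with $x=\mu t^-$ leaves through $\Delta^+$ close to $\zeta^+w'$. As in the proof of proposition~\ref{p.descent}, it then reaches $V_1'$. By compactness, some $p\in V_1'$ satisfies $\sigma\dashv p$. Proposition~\ref{p.descent} gives $p\dashv\sigma$, so $p\in\cC_X$.
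\end{itemize}
Let $W$ be a short open flow box around $V_1$. By proposition~\ref{p.descent}, it contains no non-wandering point, and $\sigma$ belongs to the $\omega$-limit set of each of its points. For the flow of $X_0$, choose an open set $U$ with $V_1'\subset U$ and $\overline U\subset W$. These inclusions persist for close flows. This proves (I) and (II) in dimension $3$.

\subsection{Higher dimensions}\label{ss.higher}
Let $d=\dim(M)>3$. Perform the construction on $S^3$, and embed $S^3\times D^{d-3}$ in a ball of $M$. On this product take the vector field $(X_0,-cy)$, where $y\in D^{d-3}$ and $c$ is so large that $S^3\times\{0\}$ is $2$-normally attracting. Extend it arbitrarily to $M$.

We use the persistence of normally hyperbolic manifolds \cite[section 3 and theorem 4.1]{HPS} in the following form. Each $C^{1+\alpha}$-close vector field $X$ has an invariant sphere $S_X$, which is a graph over $S^3$, small in $C^1$ and uniformly bounded in $C^{1+\alpha}$. A fixed forward invariant neighborhood retracts onto $S_X$ along the strong stable leaves. This retraction $\pi_X$ commutes with the flow and is $C^0$-close to the standard projection, and the orbits of $p$ and $\pi_X(p)$ are forward asymptotic.

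The flow on $S_X$, read in $S^3$, is close to that of $X_0$ in our sense. So it satisfies (I)--(III). The orbits $\sigma$ and $\gamma$ are hyperbolic in $M$, and $q$ is a sink in $M$. Replace $U$ by its product with a small ball of $D^{d-3}$. For $X$ close enough, this set contains $V_1'$ and is sent into $W$ by $\pi_X$. Its points are therefore wandering, and have the same $\omega$-limit sets as their projections. Hence (I)--(III) hold in $M$, and the Main Theorem is proved.

\end{document}
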